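\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[tbtags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[a4paper, total={6.3in, 9in}]{geometry}

\DeclareMathOperator{\tr}{tr}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{remark*}{Remark}
\newtheorem{corollary}{Corollary}
\newcommand{\veps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gs}{\mathfrak{g}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sumst}{\sideset{}{^*}\sum}
\allowdisplaybreaks

\title{A logarithmic step beyond the square root\\ in the Bombieri-Vinogradov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

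\begin{abstract}
We prove that, for every fixed $B$, the primes up to $x$ are equidistributed in all reduced residue classes to almost all moduli $q\le x^{1/2}(\log x)^B$. The bound of Sedunova \cite{Se} gives this for $q=o(x^{1/2}(\log x)^{-2})$. The residue class may depend on $q$ in any way. We use a large sieve inequality for the Gowers $U^3$ norm and a convexity argument over the small prime factors of a typical modulus.
\end{abstract}

\section{Introduction}
Let $\Lambda$ be the von Mangoldt function. For $q\ge1$ put
$$
\psi(y;q,a)=\sum_{\substack{n\le y\\ n\equiv a\,(q)}}\Lambda(n),\qquad
E(x;q)=\max_{y\le x}\max_{(a,q)=1}\left|\psi(y;q,a)-\frac{y}{\varphi(q)}\right|,
$$
and write $q\sim Q$ for $Q<q\le2Q$. The Brun-Titchmarsh inequality gives $\sum_{q\sim Q}E(x;q)\ll x$ for $Q\le x^{3/5}$, say. Equidistribution to almost all moduli of size $Q$ amounts to replacing this bound by $o(x)$. The Bombieri-Vinogradov theorem does so when $Q$ is somewhat smaller than $x^{1/2}$.

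\begin{theorem*}[Bombieri-Vinogradov, in the form of \cite{Se}]
If $A>0$ and $Q\le x^{1/2}(\log x)^{-A}$, then
$$\sum_{q\le Q}E(x;q)\ll_A\frac{x}{(\log x)^{A-2}}.$$
\end{theorem*}

This yields equidistribution only for $A>2$. Our main result yields it for every real $A$, including $A=0$ and negative $A$.

\begin{theorem}[Bombieri-Vinogradov, beyond the square root]\label{main}
Let $B$ be any fixed real number. As $x\to\infty$ we have, uniformly for $1\le Q\le x^{1/2}(\log x)^B$,
$$\sum_{q\sim Q}\ \max_{y\le x}\ \max_{(a,q)=1}\left|\psi(y;q,a)-\frac{y}{\varphi(q)}\right|=o(x).$$
\end{theorem}

Markov's inequality and partial summation give the following consequence.

\begin{corollary}
Let $Q=x^{1/2}(\log x)^B$. For all but $o(Q)$ moduli $q\le Q$ we have $\pi(x;q,a)=(1+o(1))\pi(x)/\varphi(q)$ simultaneously for all $a$ coprime to $q$.
\end{corollary}

Earlier work on the power of the logarithm, such as \cite{DIT}, \cite{Ti} and \cite{Se}, stays below $x^{1/2}$. Bombieri, Friedlander and Iwaniec \cite{BFI} obtained the bound $o(x)$ for $Q\le x^{1/2+o(1)}$ when $a$ is one fixed integer. Zhang \cite{Zh} and Polymath \cite{Po} passed $x^{1/2}$ for smooth moduli, with the maximum over $a$ outside the sum. The closest result to ours is due to Maynard \cite[Theorem 1.1]{Ma}. He keeps the maximum inside the sum and reaches $x^{1/2+o(1)}$, for moduli with a divisor close to $x^{1/10}$. In Theorem \ref{main} the sum is over all moduli.

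\begin{remark*}
One would like to have the bound $x(\log x)^{-A}$ for $Q=x^{1/2+\delta}$, as the Elliott-Halberstam conjecture predicts. We do not prove this, and we obtain no rate in Theorem \ref{main}. In particular the bound of \cite{Se} remains the stronger one for $A>2$. Our proof discards $o(Q)$ moduli, the primes among them.
\end{remark*}

Let us describe the moduli that we keep. Write $L=\log x$ and fix $0<\delta\le1/200$. Cut the primes in $(\exp L^{1/4},\exp L^{1/2}]$ into \emph{blocks} of $J=\lfloor L^{1/3}\rfloor$ consecutive primes, ignoring the remainder, and put $\ell=\lfloor\frac15\log L\rfloor$. We call $q$ \emph{typical} if
\begin{itemize}
\item $\tau(q)\le L^2$, and $q$ has a prime factor in $[x^\delta,x^{1/200}]$;
\item $q$ has prime factors in at least $\ell$ blocks, and no two in the same block.
\end{itemize}
By an upper bound sieve and the Tur\'an-Kubilius inequality, all but $O(\delta Q)+o(Q)$ integers $q\sim Q$ are typical when $x^{1/3}\le Q\le x$.

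For a sequence $\alpha$ write $\alpha(\chi)=\sum_n\alpha_n\chi(n)$ and $\|\alpha\|^2=\sum_n|\alpha_n|^2$. A star restricts a sum to primitive characters or to reduced residues. The heart of the paper is the following estimate.

\begin{proposition}[Type II sums]\label{typeII}
Fix $\eta,A,C>0$ and let $L^{-C}\le Qx^{-1/2}\le L^C$. Let $\beta_1,\beta_2,\alpha$ be supported on integers $\asymp R$, $\asymp H$, $\asymp x/RH$ respectively, where
$$x^{1/250}\le R\le H,\qquad x^{2/5+\eta}\le RH\le x^{1/2-\eta}.$$
Suppose that $\alpha,\beta_1,\beta_2$ and $\beta=\beta_1*\beta_2$ are $O(L^C)$. Then
$$\sum_{\substack{q\sim Q\\ q\text{ typical, squarefree}}}\max_{(a,q)=1}\Big|\sumst_{\chi\,(q)}\chi(a)\alpha(\chi)\beta(\chi)\Big|\ll\frac{Qx}{L^A}.$$
\end{proposition}

The large sieve gives $Q^2x^{1/2}L^{O(1)}$ here. We show that if this were close to the truth, then a certain function $G$ would be biased on so many progressions that its $U^3$ norm would be large. Lemma \ref{U3sieve} transfers this norm to a function modulo $q$ which no longer depends on $a$, and Lemma \ref{decrement} shows that the norm of this function is small for most $q$. The passage from progressions to the $U^3$ norm goes back to Gowers \cite{Go}. Lemma \ref{decrement} is in the spirit of Tao's entropy decrement argument \cite{Ta}, and it uses the uniform convexity of Gowers norms, which was studied by Hatami \cite{Ha}.

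Sums with one or three long smooth variables are handled by a second estimate. As in \cite{Po} and \cite{Ma}, the saving comes from a small factor of the modulus. Let $\gs(\chi)=q^{-1/2}\sum_{b\,(q)}\chi(b)e(b/q)$.

\begin{proposition}\label{gauss}
Let $x^{0.499}\le Q\le x^{0.501}$ and $j\in\{1,-3\}$. Let $\alpha$ and $\gamma$ be supported on $[1,x^{0.11}]$ and $[1,x^{0.61}]$. Then
$$\sum_{q}\max_{(a,q)=1}\Big|\sumst_{\chi\,(q)}\chi(a)\gs(\chi)^j\alpha(\bar\chi)\gamma(\chi)\Big|\ll_\veps x^{\veps-\delta/2}Q^2\|\alpha\|\|\gamma\|,$$
where $q\sim Q$ runs over the squarefree numbers with a prime factor in $[x^\delta,x^{1/200}]$.
\end{proposition}

\subsection{Effectivity}
Neither proposition uses any zero-free region. Zeros of $L$-functions enter Theorem \ref{main} only through the Siegel-Walfisz theorem, applied to conductors up to a power of $L$. The recent exclusion of Landau-Siegel zeros \cite{OA} makes that step effective. We do not use it.

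\section{Proof of Theorem \ref{main}}
Throughout, $x$ is large and $\veps>0$ is arbitrarily small, not always the same. We write $X\lessapprox Y$ for $X\ll L^{O(1)}Y$. The exponent here may depend on $C$, but not on $A$.

Let $\Delta_tF(y)=F(y)\overline{F(y+t)}$. For functions on $\Z/q\Z$ put $\hat F(h)=\frac1q\sum_yF(y)e(-hy/q)$ and
\begin{gather*}
\|F\|_p^p=\frac1q\sum_y|F(y)|^p,\qquad F\star F'(t)=\frac1q\sum_yF(y)\overline{F'(y+t)},\\
\|F\|_{U^2}^4=\|F\star F\|_2^2,\qquad \|F\|_{U^3}^8=\frac1q\sum_t\|\Delta_tF\|_{U^2}^4.
\end{gather*}
Thus $\|F\|_{U^2}^4=\sum_h|\hat F(h)|^4$. These norms are invariant under translation, modulation and dilation by units. For functions on $\Z$ we define the norms and $\star$ in the same way, with $\frac1q\sum_{\Z/q\Z}$ replaced by $\frac1M\sum_\Z$ for a parameter $M$, and we put $\hat f(\theta)=\sum_mf(m)e(-m\theta)$.

For squarefree $q$ and $p\mid q$, let $E_p$ denote averaging over the $p$-coordinate of $\Z/q\Z$. Let $\mathsf P$ be the orthogonal projection onto the span of the primitive characters. It is the product of the operators $\mathbf 1_{p\nmid y}(I-\frac p{p-1}E_p)\mathbf 1_{p\nmid y}$. Hence $\mathsf PE_p=0$, and $\mathsf P$ increases the above norms by a factor at most $12^{\omega(q)}\le\tau(q)^4$.

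\subsection*{Auxiliary lemmas}

\begin{lemma}[Fundamental lemma, {\cite[Theorem 19.1]{Ko}}]\label{fund}
Let $\mathcal P$ be a set of primes up to $z$, and let $\varrho$ be the indicator of the integers with no prime factor in $\mathcal P$. Let $D=z^u$ with $u$ large. There are weights $\lambda_d^\pm\in\{0,\pm1\}$, supported on squarefree $d\le D$ composed of primes of $\mathcal P$, such that $\varrho^\pm=1*\lambda^\pm$ satisfy $\varrho^-\le\varrho\le\varrho^+$ and
$$\sum_d\frac{\lambda_d^\pm}d=(1+O(u^{-u/2}))\prod_{p\in\mathcal P}\Big(1-\frac1p\Big).$$
\end{lemma}

\begin{lemma}[Young \cite{Yo}]\label{young}
Let $Q,X\le x^2$, and let $c(a,b)$ be supported on coprime pairs with $b\ge1$ and $1\le|a|b\le X$. Then
$$\sum_{q\le Q}\mu^2(q)\sumst_{u\,(q)}\Big|\sum_{(b,q)=1}c(a,b)e\Big(\frac{ua\bar b}q\Big)\Big|^2\ll x^\veps(Q^2+X)\|c\|^2.$$
\end{lemma}

\begin{proof}
Young's large sieve for rationals is the same bound for
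$$\sum_{q\le Q}\ \sumst_{\chi\,(q)}\Big|\sum_{a,b} c(a,b)\bar\chi(a)\chi(b)\Big|^2.$$
(This is \cite[Theorem 1.1]{Yo} with $k=1$ and $T\asymp1$; the integral over $t$ there is removed by the Sobolev-Gallagher inequality.) Expand in multiplicative characters of $u$, and write $q=fg$ where $f$ is the conductor. Evaluating the Gauss sums, we find that our sum equals
$$\sum_{fg\le Q}\frac{\mu^2(fg)f}{\varphi(fg)}\sumst_{\chi\,(f)}\Big|\sum_{d\mid g}d\mu(g/d)\sum_{d\mid a,\ (b,g)=1}c(a,b)\bar\chi(a)\chi(b)\Big|^2.$$
Young's bound, applied to the pairs $(a/d,b)$, shows that this is
\[
\ll x^\veps\sum_{g\le Q}\sum_{d\mid g}\frac{d^2}g\Big(\frac{Q^2}{g^2}+\frac Xd\Big)\sum_{d\mid a}|c(a,b)|^2\ll x^\veps(Q^2+X)\|c\|^2.\qedhere
\]
\end{proof}

Fix a Schwartz function $w_0\ge\mathbf 1_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Given $N$, put
\begin{equation}\label{nu}
\nu_q(y)=\frac qN\sum_{\substack{n\in\Z\\ ny\equiv1\,(q)}}w_0\Big(\frac nN\Big)=\mathbf 1_{(y,q)=1}\sum_{|h|\le q/N}\hat w_0\Big(\frac{hN}q\Big)e\Big(\frac{h\bar y}q\Big).
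\end{equation}

\begin{lemma}\label{cubes}
Let $q\le x$ be squarefree and $N^5\ge q^4x^\eta$. Then $\|\nu_q\|_{U^3}\ll1$, and for $d,d'\mid q$
\begin{equation}\label{pairs}
\nu_d\star\nu_{d'}(t)\ll x^\veps\big(1+N^{-1}q^{1/2}(t,q)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We begin with \eqref{pairs}. Since $E_p\nu_d\le\nu_{d/p}$, we may assume $d=d'$. Put $g=(t,d)$ and $H=d/N$. By \eqref{nu} and Weil's bound, the left side is
$$\ll1+\frac{x^\veps}d\sum_{\substack{|h|,|h'|\le H\\ \text{not both }0}}(h-h',g)\Big(\frac dg\Big)^{1/2}\Big(h,h',\frac dg\Big)^{1/2}\ll1+x^\veps\frac{H^2+Hg}{(dg)^{1/2}}.$$
This suffices, because $H^2\le d^{1/2}$.

For the $U^3$ norm put $H=q/N$, so that $H^5\le qx^{-\eta}$. We may assume $H\ge1$. Consider the eight linear forms $l_\omega=y+\omega\cdot s$, $\omega\in\{0,1\}^3$, in the variables $(y,s)\in\mathbb F_p^4$. For $h\in\Z^8$ let $S(h;p)=\sum e(\sum_\omega h_\omega\bar l_\omega/p)$, summed over the points where no $l_\omega$ vanishes. By homogeneity and the Chinese remainder theorem,
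\begin{equation}\label{cubesum}
\|\nu_q\|_{U^3}^8\ll1+q^{-4}\sum_{0<|h|_\infty\le H}\ \prod_{p\mid q}|S(h;p)|.
\end{equation}
We claim that there are a nonzero polynomial $T\in\Z[h]$ and a finite union $\mathcal Z\subset\{T=0\}$ of linear subspaces of codimension at least $3$ such that, with all conditions read modulo $p$,
\begin{equation}\label{strata}
S(h;p)\ll p^2\ \text{ if }T(h)\ne0,\qquad \ll p^{5/2}\ \text{ if }h\notin\mathcal Z,\qquad \ll p^3\ \text{ if }h\ne0.
\end{equation}
Small primes only affect the constants, so we ignore them.

The first bound is the theorem of Katz and Laumon (see \cite[Theorem 1.1]{FK}): for a locally closed subscheme $V\subset\mathbb A^n_\Z$ with $\dim V_{\mathbb C}\le d$, the sum of $e(h\cdot v/p)$ over $V(\mathbb F_p)$ is $O(p^{d/2})$ for $h$ outside a fixed hypersurface. We take for $V$ the set of points $(\bar l_\omega)_\omega$. We multiply $T$ by linear forms to ensure that $\mathcal Z\subset\{T=0\}$.

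For the other bounds let $\Sigma$ be the support of $h\ne0$, and let $F=\sum_{\omega\in\Sigma}h_\omega\prod_{\omega'\in\Sigma\setminus\{\omega\}}l_{\omega'}$. By homogeneity,
$$(p-1)S(h;p)=p\,\#\Big\{F=0,\ \prod l_\omega\ne0\Big\}-p^4+O(p^3).$$
This gives the third bound. It also gives the second, by the Lang-Weil estimate, if $|\Sigma|\ge5$ and $F$ is absolutely irreducible.

So let $|\Sigma|\ge5$ and work in $\mathbb P^3$. Any three of the planes $l_\omega=0$ meet in one point. At most one further plane passes through it, and then the four vertices $\omega$ form a parallelogram. On the plane $l_\omega=0$, $\omega\in\Sigma$, the form $F$ is a product of distinct linear forms. Hence each line $l_\omega=l_{\omega'}=0$ with $\omega,\omega'\in\Sigma$ lies on exactly one irreducible factor of $F$, and each factor contains such a line. This colours the edges of the complete graph on $\Sigma$ by the factors of $F$.

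At the point belonging to a triangle, the tangent cone of $F$ is $\sum_ih_i\prod_{j\ne i}l_j$, taken over the three or four planes through the point. If it is irreducible, then only one factor passes through the point, and the triangle has one colour. For three planes it is a nonsingular conic. For four planes it is a cubic, and a line contained in this cubic must meet each $l_i=0$ where another $l_j$ vanishes. After relabelling, such a line is $l_1=\pm l_2$, $l_3=\pm l_4$, which forces $h_1=\pm h_2$ and $h_3=\pm h_4$. Call the parallelogram special in this case. If at most one parallelogram is special, then some vertex lies only in triangles of one colour. All edges then have the same colour, and $F$ is irreducible. Two special parallelograms impose at least three independent linear conditions on $h$, and so does $|\Sigma|\le4$. This proves \eqref{strata}.

Let $q_1$ and $q_0$ be the products of the primes $p\mid q$ for which $h\in\mathcal Z$ and $h=0$ respectively, so $q_0\mid q_1$. The contribution of $h$ to \eqref{cubesum} is $\ll x^\veps q^{-2}(q,T(h))^{1/2}q_1^{1/2}q_0$. For $d\mid q$, the proportions of $h$ with $d\mid T(h)$ and with $d\mid q_1$ are respectively
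$$\ll x^\veps\min(d,H)^{-1}\qquad\text{and}\qquad\ll x^\veps\min(d,H)^{-3}.$$
For the first, make a unimodular change of variables after which $T$ has constant leading coefficient in one variable. For the second, fix a subspace for each $p\mid d$ and put three of its equations in echelon form. The coordinates of $h$ are then successively determined modulo numbers $d_i\mid d$ with $\prod d_i=d^3$, and $\prod\min(d_i,H)\ge\min(d,H)^3$.

Thus $(q,T(h))$ has mean $\ll x^\veps q/H$, and $q_1^3\mathbf 1_{q_1\le H}$ has mean $\ll x^\veps$. By Cauchy's inequality the $h$ with $q_1\le H$ contribute $\ll x^\veps(H^5/q)^{3/2}$. Applying the second count to $h/q_0$, we see that there are $\ll x^\veps(H/q_0)^5$ nonzero vectors with $q_1>H$ and a given $q_0$. All of these together contribute $\ll x^\veps H^5/q$. Both contributions are $o(1)$.
\end{proof}

For a sequence $\beta$ supported on $[1,N]$ put
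$$\sigma_q(y)=\frac qN\sum_{ny\equiv1\,(q)}\beta_n.$$
In the next two lemmas it is essential that $\beta$ does not depend on $q$. We write $\E_q$ for $Q^{-1}$ times the sum over typical squarefree $q\sim Q$.

\begin{lemma}\label{decrement}
Let $|\beta_n|\le1$, $N\ge x^{2/5+\eta}$ and $Q\lessapprox x^{1/2}$. Then
$$\E_q\|\mathsf P\sigma_q\|_{U^3}^8\ll\exp\big(-(\log L)^2/16\big).$$
\end{lemma}

\begin{proof}
We first show that for any function $F$ to a squarefree modulus $q$ and any $p\mid q$,
\begin{equation}\label{convex}
\|F-E_pF\|_{U^3}^8\le2^{11}\big(\|F\|_{U^3}^8-\|E_pF\|_{U^3}^8\big).
\end{equation}
For a function $a$ of two variables let $\|a\|_\diamond^4=\frac1q\sum_{t,h}|\frac1q\sum_ya(y,y+t)e(-hy/q)|^4$. This is an $L^4$ norm of a linear transform of $a$. It is invariant under translation in either variable, and $\|F\otimes\bar F\|_\diamond=\|F\|_{U^3}^2$. Take $a=F\otimes\bar F$ and $b=(E_p\otimes E_p)a$. Then $\|b\|_\diamond\le\|\frac12(a+b)\|_\diamond$, so Clarkson's inequality gives $\|a-b\|_\diamond^4\le8(\|a\|_\diamond^4-\|b\|_\diamond^4)$. Applying to $a-b$ the operator $(I-E_p)\otimes(I-E_p)$, which has norm at most $4$, we obtain \eqref{convex}.

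Suppose that all primes of a block $\mathcal B$ divide the modulus. For $p\in\mathcal B$ put $D_p=(I-E_p)\prod_{p'\in\mathcal B\setminus\{p\}}E_{p'}$. Average out the primes of $\mathcal B$ one at a time and add up the inequalities \eqref{convex}. Since each $E_p$ is a contraction, we get
\begin{equation}\label{block}
\sum_{p\in\mathcal B}\|D_pF\|_{U^3}^8\le2^{11}\|F\|_{U^3}^8.
\end{equation}

Write a typical squarefree $q$ as $sp_1\cdots p_\ell$, where $p_i\in\mathcal B_i$ and $\mathcal B_1,\dots,\mathcal B_\ell$ are the first $\ell$ blocks containing a factor of $q$. The \emph{class} of $q$ consists of the $J^\ell$ numbers obtained by varying the $p_i$ in their blocks. Distinct classes are disjoint subsets of $[1,2^{\ell+1}Q]$, so there are at most $2^{\ell+1}QJ^{-\ell}$ of them.

Let $\mathbf q$ be the least common multiple of a class. Then $\mathbf q\le x^{1/2+o(1)}$, so $\|\sigma_{\mathbf q}\|_{U^3}\le\|\nu_{\mathbf q}\|_{U^3}\ll1$ by Lemma \ref{cubes}. For $q$ in the class, let $\sigma_q'$ be defined like $\sigma_q$ with the extra condition $(n,\mathbf q)=1$. Then
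$$D_{p_1}\cdots D_{p_\ell}\sigma_{\mathbf q}=(I-E_{p_1})\cdots(I-E_{p_\ell})\sigma_q',$$
and $\mathsf P$ maps this function to $\mathsf P\sigma_q'$. By $\ell$ applications of \eqref{block}, the sum of $\|\mathsf P\sigma_q'\|_{U^3}^8$ over the class is $\lessapprox2^{11\ell}\lessapprox1$.

Finally, for $p\mid\mathbf q/q$, the part of $\sigma_q$ with $p\mid n$ has $U^3$ norm $O(1/p)$ even with absolute values inside, by Lemma \ref{cubes} with $N/p$ in place of $N$. Hence $\|\sigma_q-\sigma_q'\|_{U^3}\ll L\exp(-L^{1/4})$. The lemma follows, since $J^\ell=\exp((\frac1{15}+o(1))(\log L)^2)$.
\end{proof}

\begin{lemma}\label{U2}
Let $\beta=\beta_1*\beta_2$, where $|\beta_i|\le1$ and $\beta_1,\beta_2$ are supported on integers $\asymp R$ and $\asymp H$. If $RH\asymp N\le Q\le x^{2/3}$, then
$$\E_q\|\mathsf P\sigma_q\|_{U^2}^4\ll x^\veps\Big(\frac Q{NH}+\frac HQ\Big).$$
\end{lemma}

\begin{proof}
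It suffices to bound the mean of $\sum^*_{u\,(q)}|\hat\sigma_q(u)|^4$. Cauchy's inequality in the variable $r\asymp R$ gives $|\hat\sigma_q(u)|^2\ll H^{-1}+|X_q(u)|$, where
$$X_q(u)=\frac1{RH^2}\sum_{\substack{r\asymp R,\ n\ne n'\\ (rnn',q)=1}}\beta_2(n)\overline{\beta_2(n')}\,e\Big(\frac{u(n-n')\overline{rnn'}}q\Big).$$
As $\sum_u|\hat\sigma_q(u)|^2\le q/N$, it follows that $\sum^*_u|\hat\sigma_q(u)|^4\ll Q/NH+\sum^*_u|X_q(u)|^2$.

Put $g=(n-n',rnn')$ and write $(n-n')/rnn'=a/b$ in lowest terms, so that $|a|b\ll RH^3$. Any other triple giving the same fraction has product $bg'$ with $g'\asymp g$, so there are $\ll x^\veps g$ such triples. Also $g\le(n-n',r)(n-n',n^2)$, which has mean $\ll x^\veps$. Hence there are $\ll x^\veps RH^2$ pairs of triples giving the same fraction. Detect the condition $(g,q)=1$ by M\"obius inversion and apply Lemma \ref{young} for each divisor of $g$. This gives
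\[
\sum_{q\sim Q}\mu^2(q)\sumst_{u\,(q)}|X_q(u)|^2\ll x^\veps\frac{Q^2+RH^3}{RH^2}.\qedhere
\]
\end{proof}

In the last two lemmas $K$ is a positive integer, $K^3\le Q$ and $M=KQ\le x$.

\begin{lemma}[Large sieve for Gowers norms]\label{U3sieve}
Let $F_q$ be functions on $\Z/q\Z$ such that $\hat F_q(h)=0$ whenever the reduced denominator of $h/q$ is less than $K$. Put $G=\mathbf 1_{[1,M]}\E_qF_q$. Then
\begin{gather*}
\|G\|_2^2\ll L^2K^{-1}\E_q\|F_q\|_2^2,\qquad \|G\|_{U^2}^4\ll x^\veps K^{-3}\E_q\|F_q\|_{U^2}^4,\\
\|G\|_{U^3}^8\ll L^4K^{-4}\E_q\|F_q\|_{U^3}^8+x^\veps K^{-3}\E_q\|F_q\star F_q\|_4^4.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\Phi(\theta)=\min(M,\|\theta\|^{-1})$, so that $\int_0^1\Phi\ll L$. The reduced fractions with denominator in $[D,2D)$ are $(2D)^{-2}$-spaced, and each occurs $O(Q/D)$ times as $h/q$. Therefore
\begin{equation}\label{farey}
\E_q\sum_{h\,(q)}\Phi(\theta-h/q)=O(LQ)+\Psi(\theta),\qquad\int_0^1\Psi\ll KL,
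\end{equation}
where $\Psi\ge0$ is the contribution of the denominators less than $K$. By Cauchy's inequality,
\begin{equation}\label{Ghat}
|\hat G(\theta)|^2\ll LQ\,\E_q\sum_h|\hat F_q(h)|^2\Phi(\theta-h/q).
\end{equation}
Integration gives the first claim. The same proof applies on $[-M,M]$.

Deleting the frequencies with denominator less than $K$ is an operator of norm at most $\tau(q)^2$ on $L^\infty(\Z/q\Z)$. So the first claim and Riesz-Thorin interpolation give, for $p=2,4$,
$$\sum_{|t|\le M}|\E_qF_q\star F_q(t)|^p\ll x^\veps\frac MK\,\E_q\|F_q\star F_q\|_p^p.$$
Put $r(t)=\sum_m\Delta_tG(m)$. Then $\sum_t|r(t)|^p$ is an integral of a product of $p$ values of $|\hat G|^2$. Replace one of them by the majorant \eqref{Ghat} and transform back. We get $\sum_t|r(t)|^p\ll L^2Q\sum_t|r(t)|^{p-1}|\E_qF_q\star F_q(t)|$. By H\"older's inequality,
\begin{equation}\label{energy}
\sum_t|r(t)|^p\ll x^\veps M^{p+1}K^{-p-1}\E_q\|F_q\star F_q\|_p^p.
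\end{equation}
The case $p=2$ is the second claim.

For the third, put $C(s,v)=\sum_m\Delta_s\Delta_vG(m)$ and $Z(v,\theta)=|\widehat{\Delta_vG}(\theta)|$, so that
$$S:=M^4\|G\|_{U^3}^8=\sum_{s,t}|C(s,t)|^2=\sum_v\int_0^1Z(v,\theta)^4\,d\theta.$$
In $C(s,t)$ replace the factor $G(m)$ by its definition, and apply Cauchy's inequality in $q$. Open the square, and let $v$ be the difference of the two values of $m$. This gives
$$S\ll\E_q\sum_v\int_0^1\big|\widehat{\Delta_v(\mathbf 1_{[1,M]}F_q)}\big|\,Z^3\,d\theta\le\E_q\sum_{b,h\,(q)}|\widehat{\Delta_bF_q}(h)|\int_0^1\Phi(\theta-h/q)\sum_{v\equiv b\,(q)}Z(v,\theta)^3\,d\theta.$$
Use $\sum Z^3\le(\sum Z^2)^{1/2}(\sum Z^4)^{1/2}$ and H\"older's inequality with exponents $4,4,2$. Writing $\Phi_q(\theta)=\sum_h\Phi(\theta-h/q)$, we get
\begin{gather}\label{holder}
S\ll\big(LQ\,\E_q\|F_q\|_{U^3}^8\big)^{1/4}S_1^{1/4}S_2^{1/2},\\
S_1=\E_q\sum_{v\equiv v'\,(q)}\int_0^1\Phi_q(\theta)Z(v,\theta)^2Z(v',\theta)^2\,d\theta,\qquad S_2=\E_q\sum_v\int_0^1\Phi_q(\theta)Z(v,\theta)^4\,d\theta.\notag
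\end{gather}

Let $\mathcal E=\sum_t|r(t)|^4$. The Fourier coefficients of $Z(v,\cdot)^2$ are $C(s,v)=C(v,s)$. Hence $\int(\sum_vZ^2)^2=\mathcal E$. Moreover the Fourier coefficients of $\sum_vZ(v,\theta)^4$ are sums of the numbers
$$\sum_vC(s,v)\overline{C(s',v)}=\int_0^1 Z(s,\theta)^2Z(s',\theta)^2\,d\theta\ge0.$$
So this function is largest at $\theta=0$, where it equals $\mathcal E$. By \eqref{farey} we obtain $S_2\ll LQS+KL\mathcal E$. Since $\Phi_q\ll LM$ and a nonzero $v-v'$ has $O(x^\veps)$ divisors, we also have $S_1\le S_2+O(x^\veps K\mathcal E)$.

If $x^\veps K\mathcal E\le LQS$, then \eqref{holder} gives $S\ll L^4Q^4\E_q\|F_q\|_{U^3}^8$. Otherwise $S\le x^\veps K\mathcal E/Q$, and we apply \eqref{energy} with $p=4$.
\end{proof}

For functions $f_i$ supported on $[1,M]$ and integers $k=(k_1,\dots,k_j)$ with $k_1=0$, put
$$\Gamma_k(f_1,\dots,f_j)=\frac1{MQ}\sum_{q\sim Q}\sum_m\prod_{i=1}^jf_i(m+k_iq).$$
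Here $q$ runs over all integers $q\sim Q$. The form vanishes unless all $|k_i-k_{i'}|<K$, and we sum only over such $k$. A dash means that the $k_i$ are distinct. All our bounds for $\Gamma_k$ remain valid if some of the arguments are conjugated.

\begin{lemma}\label{vN}
Let $F$ and $f$ be supported on $[1,M]$, and suppose that
\begin{equation}\label{hyp}
\|f\|_2\lessapprox1,\quad\|f\|_\infty\lessapprox K,\quad\big\||f|^2\big\|_{U^2}^4\ll x^\veps K,\quad\sum_{t\ne0}\tau(t)^2\|\Delta_tf\|^2\lessapprox M^2.
\end{equation}
Then
\begin{equation}\label{three}
K^{-2}\sideset{}{'}\sum_k|\Gamma_k(F,f,f)|\ll x^\veps\|F\|_2\big(\|f\|_{U^2}^2+Q^{-1/2}\big).
\end{equation}
Let $\cR=-\cR\subset\{0<|k|<K\}$ be such that each $0<|s|\le M$ has at most $\Upsilon$ divisors in $\cR$, where $\Upsilon\ll x^\veps$. Let $\sum^{\cR}$ run over the $k$ with distinct entries and $k_2-k_3,k_2-k_4,k_3-k_4\in\cR$. Then
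\begin{equation}\label{four}
K^{-3}\sideset{}{^{\cR}}\sum_k|\Gamma_k(f,f,f,f)|^2\lessapprox\|f\|_2^2\big(\Upsilon\|f\|_{U^3}^4+x^\veps(K/Q)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathbf 1_{q\sim Q}$ as a Fourier integral, at a cost $O(L)$. The factor $e(q\theta)$ only modulates the first two functions, which affects none of the bounds below. So we may let $q$ run over $\Z$.

Put $C_F(s,v)=\sum_m\Delta_s\Delta_vF(m)$ and
$$\cU_{a,c}(F)=\sum_{a\mid s}\sum_{c\mid v}C_F(s,v)=\sum_{a\mid s}\sum_{b\,(c)}\Big|\sum_{m\equiv b\,(c)}\Delta_sF(m)\Big|^2,\qquad\cV(F)=\sum_{a,c\in\cR}\cU_{a,c}(F).$$
The sums $\sum_{c\mid v}C_F(s,v)$ and $\sum_sC_F(s,v)$ are nonnegative. So we may bound first the number of $a\mid s$ and then the number of $c\mid v$. Separating $s=0$ and $v=0$, we find
\begin{equation}\label{V}
\cV(F)\ll\Upsilon^2M^3\|F\|_{U^2}^4+\Upsilon K\|F\|^4+K^2\sum_m|F(m)|^4.
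\end{equation}
If $a,b$ and $c=a-b$ are nonzero, two applications of Cauchy's inequality give
\begin{equation}\label{cs}
\begin{split}
\Big|\sum_{m,q}F_1(m)F_2(m+aq)F_3(m+bq)\Big|^2&\le\|F_1\|^2\sum_h\sum_{m\equiv m'\,(c)}\Delta_{ah}F_2(m)\Delta_{bh}F_3(m')\\
&\le\|F_1\|^2\,\cU_{a,c}(F_2)^{1/2}\,\cU_{b,c}(F_3)^{1/2}.
\end{split}
\end{equation}
Take for $\cR$ the set of all $0<|k|<K$, with $\Upsilon\ll x^\veps$. By H\"older's inequality, the left side of \eqref{three} is $\ll LM^{-2}\|F\|\cV(f)^{1/2}$. So \eqref{three} follows from \eqref{V}.

For \eqref{four}, Cauchy's inequality in $m$ gives
$$|MQ\,\Gamma_k|^2\lessapprox M\|f\|_2^2\sum_hI_k(h),$$
where $I_k(h)$ is a bound for $|\sum_{m,q}\prod_{i=2}^4\Delta_{k_ih}f(m+k_iq)|$. When $h=0$, bound one factor by $\|f\|_\infty^2$ and use the divisor bound on the other two. This gives $\sum_kI_k(0)\ll x^\veps K^4M^2$. When $h\ne0$, \eqref{cs} allows us to take
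$$I_k(h)=\|\Delta_{k_2h}f\|\,\cU_3^{1/4}\cU_4^{1/4},\qquad\cU_i=\cU_{k_i-k_2,\,k_3-k_4}(\Delta_{k_ih}f).$$
Write $\cV_t=\cV(\Delta_tf)$ and $A(h)=\sum_{0<|n|<K}\|\Delta_{nh}f\|^2$. We have $\sum^{\cR}_k\cU_i/\cV_{k_ih}\le2K$ for $i=3,4$, where $0/0$ is read as $0$. H\"older's inequality with exponents $2,4,4$ therefore gives
$$\sideset{}{^{\cR}}\sum_kI_k(h)\ll K^{1/2}A(h)^{1/2}\sum_{0<|n|<K}\cV_{nh}^{1/2}.$$
By Cauchy's inequality and the last bound in \eqref{hyp}, the sum of this over $h\ne0$ is
$$\ll K^{1/2}\Big(\sum_{n,h}\frac{\cV_{nh}}{\tau(nh)}\Big)^{1/2}\Big(\sum_{n,h}\tau(n)\tau(h)A(h)\Big)^{1/2}\lessapprox KM\Big(\sum_t\cV_t\Big)^{1/2}.$$
Finally, \eqref{V} and \eqref{hyp} show that $\sum_t\cV_t\ll M^4(\Upsilon^2\|f\|_{U^3}^8+x^\veps K/Q)$. Dividing by $K^3(MQ)^2=KM^4$, we obtain \eqref{four}.
\end{proof}

\subsection*{Proof of Proposition \ref{gauss}}
Put $U=x^{0.11}$, $V=x^{0.61}$, $T=U^{1/2}x^{0.005}$, and assume $\|\alpha\|=\|\gamma\|=1$. The bounds of Weil and Deligne for Kloosterman and hyper-Kloosterman sums give, for squarefree $q$ and $1\le|i|\le3$,
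\begin{equation}\label{kloos}
\mathcal K_i(b;q):=\sumst_{\chi\,(q)}\chi(b)\gs(\chi)^i\ll x^\veps q^{1/2}.
\end{equation}
On $[1,V]$ write $\gamma=\gamma^\sharp+\gamma^\flat$, where $\gamma^\sharp_v$ is the integral of $\hat\gamma(\theta)e(v\theta)$ over the set where $|\hat\gamma(\theta)|>T$. The integral of $|\hat\gamma|$ over this set is at most $1/T$. Also $\|\gamma^\flat\|\le1$ and $\widehat{\gamma^\flat}\ll LT$.

Since $\chi(v)=q^{-1/2}\gs(\chi)\sum_h\bar\chi(h)e(-hv/q)$ and $j+1=\pm2$, the contribution of $\gamma^\sharp$ is, by \eqref{kloos},
$$\ll x^\veps\frac{U^{1/2}}T\max_\theta\sum_{q\sim Q}\ \sumst_{h\,(q)}\min\big(V,\|\theta-h/q\|^{-1}\big)\ll x^{\veps-0.005}Q^2.$$

For $\gamma^\flat$ write $q=rs$ with $r\in[x^\delta,x^{1/200}]$ prime, and fix $r$. Put $S=2Q/r$. For characters $\chi$ modulo $s$ and $\chi'$ modulo $r$ we have $\gs(\chi\chi')=\chi(r)\chi'(s)\gs(\chi)\gs(\chi')$. We sum over $\chi'$, apply Cauchy's inequality in $s$ and $\chi$, and pass to additive characters by Gauss sums. The contribution of $r$ is then at most $S\mathcal W^{1/2}$, where for certain residues $b_s$
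$$\mathcal W=\sum_s\ \sumst_{h\,(s)}\Big|\sum_{(u,rs)=1}\sum_v\alpha_u\gamma^\flat_v\,\mathcal K_j(b_sv\bar u;r)\,e\Big(\frac{hv\bar u}s\Big)\Big|^2.$$
Opening the square produces the Ramanujan sum $c_s(vu'-v'u)$. The terms with $vu'=v'u$ give $\ll x^\veps rS^2$, by \eqref{kloos} and the divisor bound.

In the other terms fix $v$ and $v'$ modulo $r$, and let $\gamma_1,\gamma_2$ be the restrictions of $\gamma^\flat$ to these classes. We still have $\hat\gamma_i\ll LT$. For fixed $u,u'$, the sum over $s$ is now a function of $n=vu'-v'u$. It is $\ll x^\veps r\sum_s(s,n)\ll x^\veps rS$, and $|n|\le UV$. By Parseval's identity and Cauchy's inequality, these terms contribute
$$\ll x^\veps r^3S(UV)^{1/2}\max_{\gamma_1}\Big(\int_0^1\Big(\sum_{u\le U}|\hat\gamma_1(u\theta)|^2\Big)^2d\theta\Big)^{1/2}.$$
Expand $|\hat\gamma_1|^2$ in a Fourier series and use the divisor bound on the nonzero frequencies. The integral is $\ll U^2+x^\veps U\int|\hat\gamma_1|^4\ll x^\veps UT^2$. Hence $\mathcal W\ll x^\veps(rS^2+r^3Sx^{0.475})$, and
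$$S\mathcal W^{1/2}\ll x^\veps Q^2(r^{-3/2}+x^{-0.012}).$$
Summing over $r$ completes the proof. \qed

\subsubsection*{Type I and type III sums}
Call $w$ \emph{smooth} if $w^{(i)}(t)\ll_{i,n}L^{i+1}(1+|t|)^{-n}$ for all $i,n\ge0$, and write $w_R(n)=w(n/R)$. Let $Q$ and $q$ be as in Proposition \ref{gauss}. Let $\phi$ be a character modulo $q_0$, where $(q_0,q)=1$ and $q_0Q\le x^{0.501}$. For primitive $\chi$ modulo $q$, Poisson summation gives
$$w_R(\phi\chi)=\frac{R\,\phi(q)\chi(q_0)\gs(\chi)}{q_0q^{1/2}}\sum_{h\ne0}\hat w\Big(\frac{hR}{q_0q}\Big)\bar\chi(h)\sum_{b\,(q_0)}\phi(b)e\Big(\frac{hb}{q_0}\Big).$$
The terms with $|h|>x^\veps q_0Q/R$ are negligible. We separate $h$ from $q$ by the formula
$$\hat w\Big(\frac{hR}{q_0q}\Big)=\frac qQ\int w\Big(\frac{\xi q}Q\Big)e\Big(-\frac{\xi hR}{q_0Q}\Big)d\xi.$$
So $w_R(\phi\chi)$ may be replaced by $\chi(\pm q_0)\gs(\chi)\alpha(\bar\chi)$, where $\alpha$ is independent of $q$, has length $x^\veps q_0Q/R$, and satisfies $\alpha_h\ll x^\veps RQ^{-1/2}$.

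Let $R\ge x^{0.393}$ and let $\gamma$ be supported on $[1,x^{0.61}]$. Proposition \ref{gauss} with $j=1$ gives
\begin{equation}\label{typeI}
\sum_q\max_{(a,q)=1}\Big|\sumst_{\chi\,(q)}\chi(a)\gamma(\chi)w_R(\phi\chi)\Big|\ll x^{\veps-\delta/2}Q^2(q_0R)^{1/2}\|\gamma\|.
\end{equation}
Next take three smooth weights of lengths $R_i\le x^{0.41}$ with $R_1R_2R_3\ge x^{0.896}$, and let $\alpha$ be supported on $[1,x^{0.11}]$. The product of the three dual variables is at most $x^{0.61}$. After complex conjugation, Proposition \ref{gauss} with $j=-3$ gives
\begin{equation}\label{typeIII}
\sum_q\max_{(a,q)=1}\Big|\sumst_{\chi\,(q)}\chi(a)\alpha(\chi)\prod_{i=1}^3w_{i,R_i}(\phi\chi)\Big|\ll x^{\veps-\delta/2}Q^2(q_0^3R_1R_2R_3)^{1/2}\|\alpha\|.
\end{equation}

\subsection*{Proof of Proposition \ref{typeII}}
We may assume that $\alpha,\beta_1,\beta_2,\beta$ are bounded by $1$. Choose $N\asymp RH$ with $N\ge RH$, and $M=KQ\asymp x/N$ with $K$ an integer, so that $\beta$ and $\alpha$ are supported on $[1,N]$ and $[1,M]$. Up to powers of $L$ we have $K=Q/N$. Below, $\kappa>0$ depends only on $\delta$ and $\eta$, and we decrease it finitely many times. The hypotheses give
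\begin{equation}\label{sizes}
K\ge x^\kappa,\qquad K^5\le x^{-\kappa}Q,\qquad\frac Q{NH}+\frac HQ\le\frac{x^{-\kappa}}K.
\end{equation}

\subsubsection*{The function $G$ and its majorant}
For suitable $a_q$ and $|c_q|=1$, the sum in the proposition equals $NQ\sum_m\alpha_mG(m)$, where
$$G=\mathbf 1_{[1,M]}\E_qF_q,\qquad F_q(m)=\frac{c_q}N\sumst_{\chi\,(q)}\chi(a_qm)\beta(\chi)=c_q\frac{\varphi(q)}q(\mathsf P\sigma_q)(a_qm).$$
So it suffices to prove that $\|G\|_2\ll L^{-A}$ for every $A$.

The formula for the sum of the primitive characters gives $|F_q(m)|\le\sum_{d\mid q}\nu_d(a_qm)$. In particular $\|F_q\|_1\lessapprox1$ and $\|F_q\|_\infty\lessapprox K$. Let $\nu_d'$ be the part of
$$\nu_d(y)=\frac d{N\varphi(d)}\sum_{\chi\,(d)}\chi(y)w_{0,N}(\chi)$$
that comes from the characters of conductor at least $K$. It is real. By the P\'olya-Vinogradov inequality,
\begin{equation}\label{nuprime}
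\nu_d'(y)=\nu_d(y)-\hat w_0(0)\mathbf 1_{(y,d)=1}+O(x^\veps K^{3/2}/N).
\end{equation}
Put $F_q'(m)=\sum_{d\mid q}\nu_d'(a_qm)$ and $P=\mathbf 1_{[1,M]}\E_qF_q'$. Then, for some $B_0\asymp L^2$,
\begin{equation}\label{P1}
|G|\le B_0+P,\qquad\|G\|_\infty,\ \|P\|_\infty\lessapprox K.
\end{equation}

By \eqref{nu}, \eqref{nuprime} and Weil's bound, all Fourier coefficients of $F_q'$ are $\ll x^\veps Q^{1/2}/N$. Hence $\|F_q'\|_{U^2}^4\ll x^\veps K^3/Q$. Together with Lemma \ref{U2} and \eqref{sizes}, this gives $\E_q\|F\|_{U^2}^4\ll x^{-\kappa}/K$ for both $F=F_q$ and $F=F_q'$. In both cases \eqref{pairs} gives
$$|F\star F(t)|^4\ll x^\veps\big(|F\star F(t)|^2+K^4(t,q)^2q^{-2}\big),$$
so that $\E_q\|F\star F\|_4^4\ll x^\veps(x^{-\kappa}/K+K^4/Q)$. Now Lemma \ref{U3sieve}, with Lemmas \ref{cubes} and \ref{decrement}, yields
\begin{gather}
\|G\|_2\lessapprox1,\qquad\|G\|_{U^2}^2,\ \|P\|_{U^2}^2\ll x^{-\kappa}K^{-2},\label{P2}\\
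\|G\|_{U^3}^8\ll\exp\big(-(\log L)^2/20\big)K^{-4},\qquad\|P\|_{U^3}^8\lessapprox K^{-4}.\label{P3}
\end{gather}

We also claim that
\begin{equation}\label{P4}
\|P\|_2\ll x^{-\kappa}.
\end{equation}
Consider $M^{-1}\sum_m\gamma_mP(m)$ with $\|\gamma\|^2=M$, and sort the characters by their conductor $f=q/q_1$. Each of them is the product of a primitive character modulo $f$ and the principal character modulo some $q_0\mid q_1$. By \eqref{typeI}, the terms with $q_1\le x^{\delta/10}$ contribute $\ll x^{-\delta/4}$. For the others we have $K\le f\le2Qx^{-\delta/10}$. We apply Cauchy's inequality and the classical large sieve for each $q_1$ and $q_0$. The terms with $f\asymp D$ then contribute $\ll x^\veps(D/Q+N^{-1/2}+1/D)$. This proves \eqref{P4}.

\subsubsection*{Correlations}
Let $f$ be $G$ or $P$, so that $|f|\le2B_0+P$. By \eqref{P1} and \eqref{P4},
\begin{equation}\label{L34}
\|f\|_3^3\ll x^{-\kappa}K,\qquad\|f\|_4^4\ll x^{-\kappa}K^2.
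\end{equation}
We check the last two conditions in \eqref{hyp}. The fourth follows from $|f|^2\le8B_0^2+2P^2$, \eqref{P4} and the divisor bound. For the third, let $F=|f|\mathbf 1_{\lambda<|f|\le2\lambda}$ with $1\le\lambda\lessapprox K$, so that $\|F\|_1\lessapprox1/\lambda$. Replacing one of the four factors in $\|F\|_{U^2}^4$ by $2B_0+P$, we get
$$\|F\|_{U^2}^4\le2B_0\|F\|_1^3+\|P\|_{U^2}\|F\|_{U^2}^3.$$
Hence $\|F^2\|_{U^2}^4\lessapprox\lambda^4(\lambda^{-3}+K^{-4})\lessapprox K$. Summing over dyadic $\lambda$ gives the third condition.

Thus Lemma \ref{vN} applies. By \eqref{three} and \eqref{P2},
\begin{equation}\label{c3}
K^{-2}\sideset{}{'}\sum_k|\Gamma_k(F,f,f)|\ll x^{-\kappa}/K\qquad\text{if }|F|=|f|^2.
\end{equation}
For two points the divisor bound gives
\begin{equation}\label{c2}
K^{-1}\sideset{}{'}\sum_k|\Gamma_k(F,\bar F')|\ll x^\veps\|F\star F'\|_1\le x^\veps\|F\|_1\|F'\|_1.
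\end{equation}
From \eqref{L34}, \eqref{c3} and \eqref{c2} we obtain
\begin{equation}\label{coinc}
K^{-3}\sum_{k\text{ not distinct}}|\Gamma_k(f,f,f,f)|\ll x^{-\kappa}/K.
\end{equation}
Combining this with \eqref{P3} and with \eqref{four} for the largest set $\cR$, we get
\begin{equation}\label{crude}
K^{-3}\sum_k|\Gamma_k(f,f,f,f)|\ll x^\veps(\|f\|_2+x^{-\kappa})/K.
\end{equation}
From now on $\kappa$ is fixed.

\subsubsection*{Reduction to a fourth moment}
For $q\sim Q$ and $1\le b\le q$ put
$$g(k)=G(b+kq),\qquad\tilde g(k)=P(b+kq),\qquad X=\frac1K\sum_kg(k).$$
Both functions vanish unless $0\le k<K$. Write $\E=Q^{-2}\sum_{q\sim Q}\sum_b$. For a weight $W$ on $\Z^j$ that depends only on the differences of the coordinates,
\begin{equation}\label{lines}
\E\,K^{-j}\sum_{k\in\Z^j}W(k)\prod_if_i(b+k_iq)=K^{1-j}\sum_{k:\,k_1=0}W(k)\Gamma_k(f_1,\dots,f_j).
\end{equation}
Set $F_q=0$ for the moduli not occurring in $\E_q$. By H\"older's inequality,
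$$\|G\|_2^2=\E\,F_q(b)\bar X\lessapprox(K\,\E|X|^4)^{1/4}.$$
So it suffices to prove that for every $A$
\begin{equation}\label{goal}
\E|X|^4\lessapprox L^{-A}/K.
\end{equation}
The bound \eqref{crude} misses this because of the factor $x^\veps$, which is much larger than the saving in \eqref{P3}. We shall remove it by sieving the differences of the $k_i$.

We need a variance estimate. If $c(j)\ll x^\veps$, then
\begin{equation}\label{var}
\E\frac1K\sum_k(1+|g(k)|^2)\Big|\frac1K\sum_{0<|j|<K}c(j)g(k+j)\Big|^2\lessapprox\frac1K\Big(\frac1K\sum_{0<|j|<K}|c(j)|^2+x^{-\kappa/2}\Big).
\end{equation}
Indeed, open the square and use \eqref{lines}. The terms with $j\ne j'$ are covered by \eqref{c3} and \eqref{c2}, since $\|G\star G\|_1\ll\|G\|_{U^2}^2$. For $j=j'$ use $|g(k)|^2\le2B_0^2+2\tilde g(k)^2$, and apply \eqref{c2} and \eqref{P4} to the second part.

\subsubsection*{Inserting a sieve}
Put $Y=L^{2A+1}$, $D=x^{\kappa/100}$, $u=\log L/\sqrt{\log\log L}$ and $z=D^{1/u}$. Let $\lambda=\lambda^+$ and $\varrho^+(k)=\sum_{d\mid k}\lambda_d$ be given by Lemma \ref{fund} for the primes in $(Y,z]$. The number $\lambda_0=\sum_d\lambda_d/d$ satisfies $L^{-1}\ll\lambda_0\le1$. Consider the matrices with indices $0\le k,k'<K$
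$$\Pi=\Big(\frac1K\Big),\qquad\Pi_d=\Big(\frac{\mathbf 1_{d\mid k-k'}-1/d}K\Big),\qquad\Theta=\Big(\frac{\varrho^+(k-k')}K\Big)=\lambda_0\Pi+\Theta',$$
where $\Theta'=\sum_d\lambda_d\Pi_d$. Put $\Omega'=\sum_d|\lambda_d|\Pi_d$ and $\Omega=\Pi+\Omega'$.

The matrix $d\,\Pi_d$ is the sum of the orthogonal projections onto the vectors $(e(hk/d))_k$ with $0<h<d$. Hence $\pm\Theta'\preceq\Omega'$ and $\pm\Theta\preceq\Omega$. The fractions $h/d$ that occur have reduced denominator greater than $Y$, and $D^2\le K$. So the large sieve bounds the operator norms:
$$\|\Omega'\|_{\rm op}\ll L/Y,\qquad\|\Omega\|_{\rm op}\ll1.$$
The entries of $\Omega$ have the form $v(k-k')/K$, where $v$ is real and even, $v\ll D$, and $v(j)\ll\tau(j)+L$ for $j\ne0$. Regard $g$ as a diagonal matrix, and define by means of the Hilbert-Schmidt norm
$$\cH(g)=\|\Omega^{1/2}g\Omega^{1/2}\|_{\rm HS}^2=K^{-2}\sum_{k,k'}v(k-k')^2g(k)\overline{g(k')}.$$
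Note that $\cH(\bar g)=\cH(g)\ge|X|^2$.

We compare $\lambda_0^3|X|^4$ with
$$\mathcal T=X\tr(\bar g\Theta g\Theta\bar g\Theta).$$
Replacing each $\Theta$ by $\lambda_0\Pi$ turns $\mathcal T$ into $\lambda_0^3|X|^4$. So the difference is $X$ times a sum of three traces, each containing a factor $\Theta'$. The matrices $\Theta$ and $\lambda_0\Pi$ have the form $\Omega^{1/2}S\Omega^{1/2}$, and $\Theta'$ has the form $\Omega'^{1/2}S\Omega^{1/2}$, with $\|S\|_{\rm op}\le1$ in each case. So each trace is at most $\|\Omega^{1/2}g\Omega'^{1/2}\|_{\rm op}\cH(g)$ in absolute value. Since $|g|\le B_0+\tilde g$,
\begin{align*}
\|\Omega^{1/2}g\Omega'^{1/2}\|_{\rm op}^2&\le\big\|\Omega^{1/2}|g|\Omega^{1/2}\big\|_{\rm op}\big\|\Omega'^{1/2}|g|\Omega'^{1/2}\big\|_{\rm op}\\
&\lessapprox\big(1+\cH(\tilde g)^{1/2}\big)\big(Y^{-1}+\cH(\tilde g)^{1/2}\big).
\end{align*}
Therefore
\begin{equation}\label{compare}
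\E|X|^4\lessapprox|\E\mathcal T|+Y^{-1/2}\,\E|X|\cH(g)+Y^{1/2}\,\E\cH(g)^{3/2}\cH(\tilde g)^{1/2}.
\end{equation}

By \eqref{lines}, \eqref{crude} and \eqref{P4} we have $\E\cH(g)^2\ll x^\veps D^4/K$ and $\E\cH(\tilde g)^2\ll x^{\veps-\kappa}D^4/K$. So the last term in \eqref{compare} is $\ll x^{-\kappa/5}/K$ by H\"older's inequality.

For the middle term, let $X_k$ and $X_k'$ be the inner averages in \eqref{var} with $c=1$ and $c=v^2$. Then
$$|X|\cH(g)\ll\frac1K\sum_k|g(k)|\Big(|X_k|+\frac{|g(k)|}K\Big)\Big(|X_k'|+\frac{D^2|g(k)|}K\Big).$$
By Cauchy's inequality, \eqref{var} and \eqref{L34},
$$\E|X|\cH(g)\lessapprox K^{-1}+D^2K^{-3/2}+D^2K^{-2}\|G\|_3^3\ll K^{-1}.$$
So the middle term is acceptable for \eqref{goal}.

\subsubsection*{The sieved sum}
It remains to bound $\E\mathcal T$. By \eqref{lines},
$$\E\mathcal T=K^{-3}\sum_kW(k)\Gamma_k(G,\bar G,G,\bar G),\qquad W(k)=\varrho^+(k_2-k_3)\varrho^+(k_3-k_4)\varrho^+(k_4-k_2).$$
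Since $|W|\le D^3$, \eqref{coinc} allows us to add or remove freely terms in which two of the $k_i$ coincide. Let
$$\cR=\Big\{0<|k|<K:\ \omega(k)\le\tfrac1{100}\log L\Big\}.$$
An integer $0<|s|\le M$ is divisible by at most $L$ prime powers. So we may take $\Upsilon=\exp((\log L)^2/99)$. On the range of $\sum^{\cR}$ we have $|W|\le L$. By Cauchy's inequality, \eqref{four}, \eqref{P3} and \eqref{sizes}, this range contributes $\ll L^{-A}/K$.

Next we show that the integers $0<|k|<K$ with $k\notin\cR$ and $\varrho^+(k)\ne0$ have density smaller than any power of $L^{-1}$. Those with $\varrho^+(k)\ne\varrho(k)$ have density $\ll u^{-u/2}+D/K$, by Lemma \ref{fund}. The others have no prime factor in $(Y,z]$ and only $O(u)=o(\log L)$ prime factors above $z$. So they have at least $n=\lfloor\frac1{200}\log L\rfloor$ prime factors up to $Y$, and their density is at most $(\sum_{p\le Y}1/p)^n/n!$. Both bounds are small enough.

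Let $W'$ be the restriction of $W$ to distinct $k_2,k_3,k_4$ whose differences are less than $K$ in size and not all in $\cR$. Since $|\varrho^+|\le\tau$, the mean square of $W'$ is $\ll L^{-2A}$. Up to terms covered by \eqref{coinc}, the contribution of $W'$ is
$$\E\,K^{-2}\sum_{k_3,k_4}g(k_3)X_{k_3}\cdot\overline{g(k_4)}\,\frac1K\sum_{k_2}W'(k_2,k_3,k_4)\overline{g(k_2)}.$$
Apply Cauchy's inequality at the dot, and then \eqref{var} for each fixed $k_3-k_4$. The first factor has mean square $\lessapprox1/K$, and the second has mean square $\lessapprox L^{-2A}/K$. Thus $\E\mathcal T\lessapprox L^{-A}/K$. This proves \eqref{goal} and Proposition \ref{typeII}. \qed

\subsection*{Deduction of Theorem \ref{main}}
By the classical Bombieri-Vinogradov theorem we may assume $Q=x^{1/2}L^{O(1)}$. Let $\mathcal Q$ be the set of typical $q\sim Q$ whose squarefull part is at most $L$, and put
$$\fD(f)=\sum_{q\in\mathcal Q}\max_{(a,q)=1}\Big|\sum_{n\equiv a\,(q)}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n)\Big|.$$
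By the Brun-Titchmarsh and Cauchy inequalities, the moduli outside $\mathcal Q$ contribute $O(\delta^{1/2}x)$ to the sum in the theorem. The Brun-Titchmarsh inequality also lets us approximate the cutoffs $n\le y$, $y\le x$, by finitely many smooth ones, at a total cost $O(\delta x)$. As $\delta$ is arbitrary, it suffices by the prime number theorem to prove that
\begin{equation}\label{final}
\fD\big(\Lambda\cdot V(\cdot/x)\big)=o(x)
\end{equation}
for fixed $\delta$ and fixed $V\in C_c^\infty(0,1)$. We shall use the fact that
\begin{equation}\label{sandwich}
|f|\le f'\quad\text{implies}\quad\fD(f)\le\fD(f')+O\Big(\sum_nf'(n)\Big).
\end{equation}

\subsubsection*{Three types of convolution}
Consider convolutions $f$ whose factors are $\ll(\tau(n)L)^{O(1)}$ and are each supported on integers of one order of magnitude, the product of these being $\asymp x$. We claim that $\fD(f)\ll xL^{-A}$ for every $A$ in the following cases.
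\begin{itemize}
\item[I.] $f=\gamma*w_R$, with $w$ smooth and $R\ge x^{0.393}$.
\item[II.] $f=\alpha*\beta$ is as in Proposition \ref{typeII}, and $\beta$ satisfies the Siegel-Walfisz condition.
\item[III.] $f=\alpha*w_{1,R_1}*w_{2,R_2}*w_{3,R_3}$, with $w_i$ smooth, $x^{0.19}\le R_i\le x^{0.41}$ and $R_1R_2R_3\ge x^{0.896}$.
\end{itemize}
In case I with $R>x^{0.51}$ this follows by summing directly over the smooth variable. In all other cases $f$ is a convolution of two sequences of length at least $x^{1/10}$, one of which satisfies the Siegel-Walfisz condition. Expand $\fD(f)$ in characters. As in the usual proof of the Bombieri-Vinogradov theorem \cite[Chapter 17]{IK}, the conductors up to a power of $L$ are negligible, and by the large sieve those of size $D$ contribute $\ll(Dx^{1/2}+x^{0.95}+x/D)L^{O(1)}$. So only the conductors above $x^{1/2}L^{-C}$ remain, for some $C=C(A)$.

For such a character write $q=q_0q'$, where $q'$ is the product of the primes that divide $q$ exactly once and divide the conductor. Then $q_0\le L^{O(1)}$, and $q'$ is typical and squarefree. The character is $\phi\chi$, with $\phi$ modulo $q_0$ and $\chi$ primitive modulo $q'$, and its conductor depends only on $\phi$ and $q'$. For each $q_0$ and $\phi$ we apply \eqref{typeI}, Proposition \ref{typeII} or \eqref{typeIII}. This proves the claim.

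\subsubsection*{Decomposition of $\Lambda$}
Fix a small $\sigma>0$, and then a small $\eta>0$. Let $\varrho,\varrho^\pm$ now be given by Lemma \ref{fund} for all primes up to $z=x^\sigma$, with $D=x^{1/1000}$ and $u=1/(1000\sigma)$. Replacing $\Lambda$ by $\varrho\Lambda$ changes \eqref{final} by $O(QzL)$. Let $\mu'=\mu\mathbf 1_{[1,x^{1/6}]}$. As $\varrho$ is completely multiplicative, Heath-Brown's identity \cite{HB} gives, on $[1,x]$,
$$\varrho\Lambda=\sum_{j=1}^6(-1)^{j-1}\binom6j(\varrho\mu')^{*j}*(\varrho\log)*\varrho^{*(j-1)}.$$
Apply a nonnegative smooth dyadic partition of unity to each variable. We get $O(L^{12})$ boxes $n_i\asymp N_i$ with $\prod N_i\asymp x$. Put $t_i=\log N_i/\log\prod N_j$. A variable with $t_i\ge1/5$ does not carry $\mu'$.

Whenever a smooth weight, such as $V$, is attached to a product of variables, we separate these variables by a dyadic partition and Mellin inversion. This introduces twists $n^{it}$. The range $|t|>L$ is negligible by rapid decay, since $\fD(f)\ll xL^{O(1)}$ for divisor-bounded $f$ by Shiu's theorem. The remaining twists preserve smoothness and the Siegel-Walfisz condition. We put each box into the first of the following cases that applies.

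\emph{Case 1: some subsum of the $t_i$ is within $2\eta$ of $\theta\in\{2/5,1/2\}$.} An integer $n\le x$ with $\varrho(n)=1$ has $O_\sigma(1)$ factorisations. So the total of these boxes is majorised by $O_\sigma(L)$ times
$$\sum_{n_1n_2=n}\varrho(n_1)\varrho^+(n_2),\qquad x^{\theta-3\eta}\le n_1\le x^{\theta+3\eta},$$
with a smooth cutoff to $n\asymp x$. On opening $\varrho^+$ the majorant becomes a combination of convolutions of type I, and its mass is $O_\sigma(\eta x)$. By \eqref{sandwich} these boxes contribute $O_\sigma(\eta x)$.

\emph{Case 2: some $t_i\ge0.395$.} In this variable replace $\varrho$ by $\varrho^+$, which gives convolutions of type I. The error is majorised by the convolution with $\varrho^+-\varrho^-$ in this variable and absolute values in the others. This is again of type I. On a dyadic range, $\varrho^+-\varrho^-$ has mean $\ll u^{-u/2}/\log z$, and $\sum_{n\le x}\varrho(n)/n\ll1/\sigma$. So the majorants of all these boxes have total mass $\ll\sigma^{-12}u^{-u/2}x$.

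\emph{Case 3: some subsum lies in $[2/5+2\eta,1/2-2\eta]$.} Let $\beta$ be the convolution of the corresponding factors. As all $t_i<0.395$, these factors can be divided into two groups, each with sum at least $0.005$. All convolutions of the factors are $O_\sigma(L)$. The Siegel-Walfisz condition for $\beta$ follows from that for the primes, on fixing all but the largest prime factor of its longest variable. So the box is of type II.

\emph{Case 4: no subsum lies in $(2/5-\eta,3/5+\eta)$, and all $t_i<0.395$.} By \cite[Lemma 3.1]{Po}, there are then three of the $t_i$ in $[1/5,2/5]$ whose pairwise sums are at least $3/5$. Their total is at least $9/10$. Replace $\varrho$ by $\varrho^+$ in these three variables. We obtain convolutions of type III. The error is majorised by three convolutions with $\varrho^+-\varrho^-$ in one of these variables and $\varrho^+$ in the other two. These are also of type III, and their total mass is bounded as in Case 2.

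Altogether, by the claim and \eqref{sandwich},
$$\limsup_{x\to\infty}x^{-1}\fD\big(\Lambda\cdot V(\cdot/x)\big)\le O_V(\sigma^{-12}u^{-u/2})+O_{V,\sigma}(\eta).$$
Letting first $\eta\to0$ and then $\sigma\to0$, we obtain \eqref{final}. This proves Theorem \ref{main}. \qed

\end{document}
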